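# Slow Mixing and Hardness of Sampling for Triangulations of Planar Point Sets

Claude

*Autonomous unpublished manuscript*

## Abstract

The flip walk on the triangulations of $n$ points in convex position mixes rapidly, and Alev, Frishberg, Sarantis and Tetali [AFST26] recently proved a bound of $\widetilde O(n^2)$. We settle the corresponding questions for general planar point sets. It is NP-hard to approximate the number of triangulations of $n$ points in general position within a factor $2^{n^{1-\varepsilon}}$, and no polynomial-time algorithm samples them approximately uniformly unless $\mathrm{NP}=\mathrm{RP}$. Unconditionally, the worst-case mixing time of the flip walk is $2^{\Theta(n)}$.

We also determine how far rapid mixing extends. With $r$ interior points the mixing time is at most $2^{O(r)}\widetilde O(n^2)$, and the exponential dependence on $r$ is necessary. The hardness results also hold for crossing-free perfect matchings and for plane graphs.

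## 1 Introduction

**Motivation.** The simplest way to generate a random triangulation of a planar point set is to flip random edges. By Lawson's theorem [Law72], this walk converges to the uniform distribution on every point set in general position. The question is how long it takes.

For points in convex position, Molloy, Reed and Steiger [MRS99] gave the first polynomial bound. It was improved to $\widetilde O(n^5)$ by McShine and Tetali [MT99], to $\widetilde O(n^3)$ by Eppstein and Frishberg [EF23], and to $\widetilde O(n^2)$ in [AFST26]. In convex position, however, triangulations can also be counted and sampled directly. A rapidly mixing chain is needed for general point sets, where the best exact counting algorithm takes time $n^{O(\sqrt n)}$ [MM16].

**General point sets.** To our knowledge, neither a polynomial upper bound nor a superpolynomial lower bound was known for the uniform flip walk on general point sets. The exponential lower bounds for lattice triangulations in [CMSS15] concern a walk that is biased towards long edges.

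Approximate counting was also unresolved. Alvarez, Bringmann, Ray and Seidel [ABRS15] point out that no polynomial-time approximation of the number of triangulations is known. Karpinski, Lingas and Sledneu [KLS14] achieve a factor $(1+\delta)^n$ in quasi-polynomial time. Eppstein [Epp20] proved that exact counting is #P-complete for polygons with holes. His reduction turns the segments of an arrangement into narrow corridors, and it relies on the polygon boundary to exclude unwanted edges.

**Double chains.** Two flat convex arcs that bulge towards each other form a *double chain*. García, Noy and Tejel [GNT00] showed that a double chain has roughly $8^n$ triangulations, against $4^n$ for a convex polygon. The gain comes from the many ways of filling the space between the arcs. Lubiw and Pathak [LuP15] and Pilz [Pil14] used double chains as gadgets for the hardness of flip distance. The difficulty in using them for counting is that a point set has no boundary. Every arc can send edges to every other arc, and all the resulting triangulations must be accounted for.

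**Our contribution.** We bound the number of triangulations of an arbitrary collection of small flat arcs, by encoding the triangles between two arcs as a word in $\pm1$. The bound shows that the growth rate $8$ is reached only when the arcs pair off, fractionally and without crossings, with arcs that bulge towards them. We then add nearly horizontal double chains that are forced to stay paired. These act as walls and take the place of the missing boundary.

Write $\operatorname{tr}(X)$ for the number of triangulations of $X$. All point sets below are in general position.

**Theorem 1.1 (Hardness of Counting and Sampling).** *Fix $\varepsilon>0$. It is NP-hard to approximate $\operatorname{tr}(X)$ within a factor $2^{n^{1-\varepsilon}}$, for sets $X$ of $n$ points with polynomially bounded integer coordinates. Unless $\mathrm{NP}=\mathrm{RP}$, no randomized polynomial-time algorithm achieves this factor, and none outputs a triangulation whose law is within total variation distance $1-1/\operatorname{poly}(n)$ of uniform.*

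By [KLS14], the factor cannot be raised to $2^{\delta n}$ unless NP has quasi-polynomial algorithms. The next two theorems need no complexity assumption. A point of $X$ is *interior* if it is not a vertex of the convex hull.

**Theorem 1.2 (Slow Mixing).** *There are constants $c,C>0$ such that, whenever $C\le r\le n-3$, some set $X$ of $n$ points with at most $r$ interior points has the following property. Every Markov chain on the triangulations of $X$ that has uniform stationary distribution and replaces at most $cr$ edges per step has mixing time at least $n^{-C}2^{cr}$. This includes the flip walk, whose relaxation time obeys the same bound.*

**Theorem 1.3 (Few Interior Points).** *On every set of $n$ points with $r$ interior points, the relaxation time, the inverse log-Sobolev constant and the mixing time of the flip walk are at most $2^{O(r)}\widetilde O(n^2)$.*

**Corollary 1.4 (Threshold for Rapid Mixing).** *The worst-case mixing time of the flip walk on $n$ points is $2^{\Theta(n)}$. The walk mixes in polynomial time on all sets with at most $r(n)$ interior points if and only if $r(n)=O(\log n)$.*

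The result of [AFST26] is used only for the factor $\widetilde O(n^2)$ in Theorem 1.3. For Corollary 1.4 the bound of [MT99] suffices.

Appendix A proves Theorem 1.1 for crossing-free perfect matchings and for plane graphs. Our method does not handle connectivity constraints, so it does not answer the analogous questions of Anand et al. [AFF+24] on non-crossing spanning trees.

## 2 Preliminaries

### 2.1 Triangulations and the Flip Walk

Let $X$ be a set of $n$ points, no three collinear. Two segments *cross* if their relative interiors meet. A *triangulation* is a maximal crossing-free set of segments with endpoints in $X$. We write $\Omega=\Omega(X)$ for the set of triangulations and $\pi$ for the uniform distribution on it. We have $|\Omega|\le30^n$ by [SS11].

A *flip* replaces the common edge of two triangles that form a convex quadrilateral by the other diagonal. The *flip walk* holds with probability $1/2$. Otherwise it picks a uniformly random non-hull edge and flips it if possible. Any two triangulations are connected by flips [Law72].

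### 2.2 Mixing Times and Functional Inequalities

The *mixing time* is the first time at which the chain is within total variation distance $1/4$ of $\pi$ from every starting state. The *relaxation time* is the inverse spectral gap.

**Fact 2.1 ([LP17, Chapters 7 and 13]).** *Let $P$ have stationary distribution $\pi$, let $0<\pi(A)\le1/2$, and put $\Phi=\pi(A)^{-1}\sum_{x\in A,\,y\notin A}\pi(x)P(x,y)$. The mixing time is at least $1/(4\Phi)$. If $P$ is reversible, the relaxation time is at least $1/(2\Phi)$.*

For $f:\Omega\to\mathbb R$ define
$$\Sigma(f)=\sum_{\{T,T'\}\text{ a flip}}(f(T)-f(T'))^2,\qquad \mathcal D(f)=\frac{\Sigma(f)}{|\Omega|}.$$
The Dirichlet form of the flip walk is at least $\mathcal D(f)/(6n)$. Write $\operatorname{Ent}_\mu g=\mathbb E_\mu[g\log g]-\mathbb E_\mu g\log\mathbb E_\mu g$.

**Fact 2.2 ([DS96]).**

1. *If $\operatorname{Ent}_\pi f^2\le\kappa\mathcal D(f)$ for all $f$, where $\kappa\ge1$, then $\operatorname{Var}_\pi f\le\kappa\mathcal D(f)$ for all $f$, and the flip walk has mixing time $O(\kappa n\log n)$.*
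2. *Either inequality holds on a Cartesian product of graphs if it holds with the same $\kappa$ on every factor.*
3. *If the smallest atom of a distribution $\mu$ is $\mu_*$, then $\operatorname{Ent}_\mu g^2\le O(\log(2/\mu_*))\operatorname{Var}_\mu g$.*

Let $\kappa_n\ge1$ be the least number such that $\operatorname{Ent}_\pi f^2\le\kappa_n\mathcal D(f)$ holds on every convex polygon with at most $n$ vertices. It is polynomial in $n$ by [MT99] and Fact 2.2(3). In our normalization, the log-Sobolev inequality of [AFST26] reads as follows.

**Theorem 2.3 ([AFST26, Theorem 1.1]).** $\kappa_n=\widetilde O(n)$.

### 2.3 Catalan Numbers and Words

A convex polygon with $j+2$ vertices has $\mathrm{Cat}_j=\frac1{j+1}\binom{2j}j$ triangulations. For $j\ge1$,
$$\binom{2j}{j}\ge\frac{4^j}{2j+1},\qquad \mathrm{Cat}_{j-1}\ge\frac{4^j}{8j^2},\qquad \mathrm{Cat}_j\le4\,\mathrm{Cat}_{j-1}.\tag{2.1}$$
An *excursion* is a nonempty word in $\pm1$ with sum zero in which no proper nonempty prefix has sum zero. There are $\mathrm{Cat}_{j-1}$ excursions of length $2j$ with a given first letter. By Hoeffding's inequality,
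$$\#\{\text{words in }\pm1\text{ of length }L\text{ and sum }\delta\}\le2^Le^{-\delta^2/(2L)}.\tag{2.2}$$

### 2.4 Perturbations

Let $p_1,\dots,p_m$ be integer points with coordinates bounded by $R$. To *perturb* them is to replace $p_i$ by $p_i+\theta(i,i^2)$ and rescale to integers, where $1/\theta$ is a sufficiently large polynomial in $m$ and $R$.

Each orientation determinant is a quadratic in $\theta$ with polynomially bounded integer coefficients and nonzero leading coefficient. So after the perturbation no three points are collinear. Their heights are distinct as well. Nonzero integer determinants keep their signs. Hence properly crossing segments still cross, and disjoint segments, whose distance is $\Omega(1/R)$, stay disjoint.

## 3 Chains and Channels

A *site system* is a set of $m$ points, called *sites*, no three collinear. Each site $v$ comes with a line that passes through $v$ and no other site, and one side of this line is designated as the *front*. Every other site is then *in front of* $v$ or *behind* $v$. Two sites form a *facing pair* if each is in front of the other.

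Let $\mathbf t_v$ be a direction vector of the line at $v$, and let $\mathbf n_v$ be a normal vector pointing to the front. Assume that the sites and these vectors have integer coordinates bounded by $R$. Given *lengths* $k_v\ge0$, replace each site by the *chain*
$$Q_v=\{q_{v,j}=v+\eta j\,\mathbf t_v-\eta^2j^2\,\mathbf n_v:\ 0\le j\le k_v\}.$$
The union $X$ of the chains is the *blow-up* of the site system. Here $n=\sum_v(k_v+1)$ and $\eta=1/(KnR^2)$, for a large absolute integer $K$. Scaling by $\eta^{-2}$ makes all coordinates integers. The segments $q_{v,j}q_{v,j+1}$ are called *chain edges*.

Each point is within $O(1/(KR))$ of its site, and $q_{v,j}-q_{v,i}=\eta(j-i)(\mathbf t_v-\eta(i+j)\mathbf n_v)$. Nonzero integer determinants have absolute value at least $1$, so the following properties hold.

- **(P1)** Three points in three different chains have the same orientation as their sites.
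- **(P2)** For $i<j$, $w\ne v$ and $q\in Q_w$, the triple $(q_{v,i},q_{v,j},q)$ has the orientation of $(v,v+\mathbf t_v,w)$. Thus the line $q_{v,i}q_{v,j}$ has a front side, which contains $Q_w$ exactly when $w$ is in front of $v$.
- **(P3)** $Q_v$ is in convex position. Its points on the front side of the line $q_{v,i}q_{v,j}$ are those with index strictly between $i$ and $j$.

In particular, $X$ is in general position.

**Lemma 3.1.**

1. *For distinct sites $u,v,u',v'$, a segment from $Q_u$ to $Q_v$ crosses a segment from $Q_{u'}$ to $Q_{v'}$ if and only if $uv$ crosses $u'v'$.*
2. *A segment $q_{v,i}q_{v,j}$ with $i<j$ is crossed by no segment with both ends outside $Q_v$. It is crossed by a segment from $q_{v,l}$ to $Q_w$, $w\ne v$, if and only if $i<l<j$ and $w$ is behind $v$. Chain edges belong to every triangulation.*
3. *Number $Q_u$ and $Q_v$ from left to right, as seen when moving from $u$ to $v$. Two segments between these chains, with index pairs $(i,j)$ and $(i',j')$, cross if and only if $(i-i')(j-j')<0$.*

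*Proof.* Two segments cross exactly when the line of each strictly separates the ends of the other. So (1) follows from (P1), and (3) follows from (P2).

For (2), a line through two points outside $Q_v$ has all of $Q_v$ on one side. A line through $q_{v,l}$ and an outside point separates the indices below $l$ from those above $l$. Together with (P2) and (P3), this gives the first two claims. By these claims and convexity, nothing crosses a chain edge. ∎

From now on, assume that every site of positive length has some site behind it. Fix a triangulation $T$ of $X$.

A *$(u,v)$-triangle* is a triangle of $T$ with two vertices in $Q_u$ and one in $Q_v$, where $u\ne v$. Its *base* is its side in $Q_u$. The base *spans* the chain edges between its ends.

- If $v$ is in front of $u$, the base is a chain edge. Otherwise the triangle would contain a point of $Q_u$.
- If $v$ is behind $u$, the base and the chain edges it spans bound a convex polygon, called the *pocket*. The pocket is degenerate if the base is a chain edge.

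Let $a_{uv}$ be the total number of chain edges spanned by bases of $(u,v)$-triangles. Put
$$\alpha_{uv}=\begin{cases}a_{uv}&\text{if }v\text{ is in front of }u,\\0&\text{otherwise,}\end{cases}\qquad L_{uv}=(2a_{uv}-\alpha_{uv})+(2a_{vu}-\alpha_{vu}).$$

**Lemma 3.2.** *For every site $u$ we have $\sum_{v\text{ behind }u}a_{uv}=k_u$. If some site is in front of $u$, then also $\sum_v\alpha_{uv}=k_u$.*

*Proof.* Order the edges of $T$ with both ends in $Q_u$ by inclusion of their spans. The spans of the maximal edges partition the chain. A maximal edge has a triangle on its back side, because some site is behind $u$. By maximality, the third vertex of this triangle is outside $Q_u$. For a non-maximal edge, the triangle on its back side lies inside a pocket. This proves the first identity.

If some site is in front of $u$, every chain edge has a triangle on its front side. By (P3), its third vertex is outside $Q_u$. ∎

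By Lemma 3.1(3), the edges of $T$ between $Q_u$ and $Q_v$, if there are any, are ordered from left to right as $e_0,\dots,e_t$. The *profile* of $T$ records $e_0$ and $e_t$ for every such pair of sites. There are at most $n^{2m^2}$ profiles. The following bound is our main tool.

**Theorem 3.3.** *The profile determines all the numbers $a_{uv}$. The number of triangulations with a given profile is at most*
$$\prod_{\{u,v\}:\,L_{uv}>0}2^{L_{uv}}\exp\left(-\frac{(\alpha_{uv}-\alpha_{vu})^2}{2L_{uv}}\right).$$

*Proof.* Two consecutive edges $e_{i-1},e_i$ and the chain edges between their ends bound a polygon. It lies weakly to the right of the line of $e_{i-1}$ and weakly to the left of the line of $e_i$. By (P1) and (P2), the only points of $X$ in that region are the vertices of the polygon. So the triangle on $e_{i-1}$ inside the polygon has its third vertex in $Q_u\cup Q_v$, and one of its sides must be $e_i$.

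Conversely, in any $(u,v)$- or $(v,u)$-triangle, the two sides other than the base are consecutive, since an edge between them would cross the base. These triangles therefore form a strip from $e_0$ to $e_t$. We call the strip, together with its pockets, the *channel* of $\{u,v\}$. It follows that $a_{uv}$ is the number of chain edges of $Q_u$ between $e_0$ and $e_t$.

Encode the channel by passing along the strip and writing one block for each triangle. For a $(u,v)$-triangle the block is as follows.

- If $v$ is in front of $u$, write $+1$.
- If $v$ is behind $u$ and the base spans $j$ chain edges, the pocket has $\mathrm{Cat}_{j-1}$ triangulations. Using a fixed bijection, write an excursion of length $2j$ that begins with $+1$.

For a $(v,u)$-triangle do the same, with $u$ and $v$ exchanged and all signs reversed.

The resulting word can be parsed uniquely. The first letter of a block tells which chain carries the base. That in turn tells whether the block is a single letter or an excursion. The word has length $L_{uv}$ and sum $\alpha_{uv}-\alpha_{vu}$.

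Every edge of $T$ joins two chains or belongs to a pocket. So the profile and the words determine $T$, and (2.2) gives the bound. ∎

## 4 Hardness and Slow Mixing for Triangulations

### 4.1 Upward Drawings and Outline of the Proof

An *upward drawing* is a bipartite graph $G$ with parts $U$ and $D$ of equal size, drawn with straight edges, in which the $D$-end of every edge is higher than its $U$-end. Its vertices are integer points with distinct heights, no three collinear. Edges may cross.

We will show that, for a suitable point set, almost every triangulation reveals a crossing-free perfect matching of $G$, provided that one exists. The following two lemmas are proved in Section 5.

**Lemma 4.1.** *It is NP-hard to decide whether an upward drawing with polynomially bounded coordinates has a crossing-free perfect matching.*

**Lemma 4.2.** *From an upward drawing $G$ one can construct in polynomial time a site system on $U\cup D\cup W\cup\{o,o_1,o_2\}$. Its coordinates are polynomial in the size and the coordinates of $G$, and the edges of $G$ keep their crossing pattern. The set $W$ is divided into pairs, called* walls. *The sites of $U\cup D\cup W$ are called* inner. *The following hold.*

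1. *The inner sites lie inside the triangle $oo_1o_2$. Every other site is behind $o$, and $o$ is behind every site of $U\cup W$.*
2. *Every edge of $G$ is a facing pair. The facing pairs within $U\cup W$ are exactly the walls.*
3. *A wall crosses no other wall and no edge of $G$. Every facing pair in $U\times D$ that is not an edge of $G$ crosses a wall.*

Let $X(G,k,h)$ be the blow-up in which the inner sites have length $k\ge2$, the site $o$ has length $h\ge0$, and $o_1,o_2$ have length $0$. With $m$ sites in all, it has $(m-3)(k+1)$ interior points and $h+3$ hull points. Every inner site has sites on both sides of its line. Put
$$Z=8^{(m-3)k}\,4^h.$$
By Lemma 3.2, every triangulation satisfies $\prod_{\{u,v\}}2^{L_{uv}}=Z$.

### 4.2 Bounding the Defect

A *weighting* assigns numbers $\beta_{uv}\ge0$ to the facing pairs of inner sites so that no two pairs of positive weight cross. Write $\beta(v)=\sum_w\beta_{vw}$. Its *defect at level $k$* is $\sum_v\delta_v$, where
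$$\delta_v=(k-\beta(v))^+\quad\text{for }v\in U\cup W,\qquad\delta_v=(\beta(v)-k)^+\quad\text{for }v\in D.$$

**Lemma 4.3.** *If a weighting has defect less than $k$ at level $k$, then its pairs of positive weight in $U\times D$ form a crossing-free subgraph of $G$ that contains a perfect matching.*

*Proof.* Write $\beta(A,B)$ for the total weight between $A$ and $B$. By Lemma 4.2(2), all the weight at $U$ goes to $D$. Since $|U|=|D|$,
$$\beta(W,D)\le\sum_{d\in D}\beta(d)-\sum_{u\in U}\beta(u)\le\sum_{v\in U\cup D}\delta_v.$$
So every wall $ww'$ has weight at least $k-\delta_w-\beta(W,D)>0$. By Lemma 4.2(3), every pair of positive weight in $U\times D$ is then an edge of $G$.

Let $A\subseteq U$, and let $N(A)$ be its neighbourhood in this subgraph. Then
$$k|A|-\sum_{u\in A}\delta_u\le\beta(A,D)\le k|N(A)|+\sum_{d\in D}\delta_d.$$
Hence $|N(A)|>|A|-1$, and Hall's theorem applies. ∎

For a triangulation $T$ of $X(G,k,h)$ and inner sites $u,v$, put $\beta_{uv}=\min(\alpha_{uv},\alpha_{vu})$. This is a weighting by Lemma 3.1(1), and $\beta(v)\le k$ by Lemma 3.2. Let $\operatorname{def}(T)$ be its defect at level $k$. It can be computed in polynomial time.

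**Lemma 4.4.** *For $\delta>0$, at most $Zn^{2m^2}\exp(-\delta^2/(6mk))$ triangulations have $\operatorname{def}(T)\ge\delta$.*

*Proof.* We have $\alpha_{vu}=0$ for $v\in\{o,o_1,o_2\}$, and $\alpha_{uo}=0$ for $u\in U\cup W$. So Lemma 3.2 gives
$$\operatorname{def}(T)=\sum_{u\in U\cup W}\sum_v(\alpha_{uv}-\alpha_{vu})^+\le\sum_{\{u,v\}\not\ni o}|\alpha_{uv}-\alpha_{vu}|.\tag{4.1}$$
The lengths $L_{uv}$ of the pairs avoiding $o$ sum to at most $3mk$. If $\operatorname{def}(T)\ge\delta$, the Cauchy–Schwarz inequality therefore gives
$$\sum_{\{u,v\}\not\ni o,\ L_{uv}>0}\frac{(\alpha_{uv}-\alpha_{vu})^2}{2L_{uv}}\ge\frac{\delta^2}{6mk}.$$
Apply Theorem 3.3 and sum over profiles. ∎

**Lemma 4.5.** *If $M$ is a crossing-free perfect matching of $G$, then at least $Zn^{-3m}$ triangulations have $\beta_e=k$ for every $e\in M$.*

*Proof.* Together, $M$ and the walls form a crossing-free perfect matching of the inner sites by facing pairs. For each pair, choose a maximal crossing-free set of segments between its two chains. By Lemma 3.1(3) there are $\binom{2k}k$ choices. Also choose a triangulation of the convex hull of every chain of positive length.

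By Lemma 3.1, the chosen segments do not cross, so they extend to a triangulation. It has $\beta_e=k$ on every matched pair, and different choices give different triangulations. The number of choices is
$$\binom{2k}k^{(m-3)/2}\mathrm{Cat}_{k-1}^{\,m-3}\,\mathrm{Cat}_{h-1},$$
with the last factor omitted if $h=0$. By (2.1) and $n\ge2k+5$, this is at least $Zn^{-3m}$. ∎

### 4.3 Proof of the Main Theorems

*Proof of Theorem 1.1.* We may assume $\varepsilon\le1/2$. Take an instance $G$ of Lemma 4.1. Let $X=X(G,k,0)$ with $k=m^a$ and $a=\lceil5/\varepsilon\rceil$. This set is computable in polynomial time and has $n=\Theta(m^{a+1})$ points. Put
$$Z_0=Zn^{-3m},\qquad\rho=n^{2m^2+3m}e^{-k/(6m)}.$$
Then $\log(1/\rho)=m^{a-1}/6-O_\varepsilon(m^2\log m)$, while $n^{1-\varepsilon}=O(m^{a-4})$. So $\rho<2^{-2n^{1-\varepsilon}}$ for large $m$.

By Lemma 4.4, at most $\rho Z_0$ triangulations have defect at least $k$. There are two cases.

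- If $G$ has a crossing-free perfect matching, then $\operatorname{tr}(X)\ge Z_0$ by Lemma 4.5. So all but a fraction $\rho$ of the triangulations have defect less than $k$.
- If it has none, then every triangulation has defect at least $k$ by Lemma 4.3. So $\operatorname{tr}(X)\le\rho Z_0$.

An approximation within a factor $2^{n^{1-\varepsilon}}$ distinguishes the cases. A randomized one would give $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.

Finally, suppose a sampler is within total variation distance $1-n^{-b}$ of uniform, for a constant $b$. In the first case its output has defect less than $k$ with probability at least $n^{-b}-\rho$. In the second case this never happens. Polynomially many repetitions give an RP algorithm for the problem of Lemma 4.1. ∎

*Proof of Theorem 1.2.* Let $G$ have the vertices
$$u_1=(-4,0),\quad u_2=(4,1),\quad u_3=(0,7),\qquad d_1=(4,8),\quad d_2=(0,2),\quad d_3=(-4,9).$$
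Its edges are those of the two perfect matchings
$$M_0=\{u_1d_1,\ u_2d_2,\ u_3d_3\},\qquad M_1=\{u_2d_3,\ u_1d_2,\ u_3d_1\}.$$
This is an upward drawing of a 6-cycle in the shape of an hourglass. Its only crossing is between $e_0=u_1d_1$ and $e_1=u_2d_3$. The number $m$ of sites is now an absolute constant.

Take $X=X(G,k,h)$, where $k=\lfloor r/(m-3)\rfloor-1$ and $h$ is chosen so that $|X|=n$. Define
$$A_i=\{T:\beta_{e_i}\ge k/2\}\quad(i=0,1),\qquad B=\Omega\setminus(A_0\cup A_1).$$
Since $e_0$ crosses $e_1$, the sets $A_0$ and $A_1$ are disjoint. By Lemma 4.5, each has size at least $Zn^{-3m}$.

Suppose $\operatorname{def}(T)<k/2$. By Lemma 4.3, all the weight at $u_1$ and $u_2$ lies on edges of $G$. Therefore
$$\beta_{e_0}+\beta_{e_1}\ge\beta(u_1)+\beta(u_2)-\beta(d_2)>k/2.$$
One of the two terms on the left is zero, so $T\in A_0\cup A_1$. Lemma 4.4 now gives $|B|\le Zn^{2m^2}e^{-k/(24m)}$.

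A triangulation in $A_i$ has more than $k/2$ edges between the two chains of $e_i$, and a triangulation in $A_{1-i}$ has none. So a Markov chain that replaces at most $k/2$ edges per step can leave $A_i$ only by entering $B$. By stationarity, the total flow into $B$ is at most $\pi(B)$. For the smaller of the two sets $A_i$ we obtain
$$\Phi\le\frac{|B|}{|A_i|}\le n^{2m^2+3m}e^{-k/(24m)}.$$
Since $k=\Omega(r)$, Fact 2.1 completes the proof. ∎

## 5 Constructing the Walls and the Drawings

### 5.1 Walls

Sites of $U$ will look up and sites of $D$ will look down. Both ends of a wall will look up, tilted just enough to face each other.

*Proof of Lemma 4.2.* Consider in turn the pairs $(u,d)\in U\times D$ that are not edges and have $d$ higher than $u$. For each, choose a point $z$ inside the segment $ud$ that lies on no edge of $G$. Choose it so that its height differs from those of all vertices and all previously chosen points.

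Only polynomially many points of $ud$ are excluded. So $z$ can be taken among the points that divide $ud$ into a fixed polynomial number of equal parts. After rescaling, all these points are integral, with coordinates bounded by a polynomial $R$.

Each $z$ is at distance at least $1/(3R)$ from every edge of $G$. Let its wall be the horizontal segment with centre $z$ and half-length $1/(4R)$. This wall crosses $ud$, and it is disjoint from all edges and all other walls. Let $W$ be the set of ends of the walls, and rescale to integers again.

Add an enclosing triangle $oo_1o_2$ whose vertices have new, distinct heights, with $o$ the lowest of all sites. Let $R'$ bound all coordinates. Any two sites differ in height by at least $1$, except for the two ends of a wall. Define the fronts as follows.

- For $v\in U\cup\{o_1,o_2\}$, the front is the half-plane above the horizontal line through $v$.
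- For $v\in D\cup\{o\}$, it is the half-plane below that line.
- For the left end of a wall, it is the half-plane above the line of slope $-1/(4R')$ through that end. For the right end, the slope is $+1/(4R')$.

The two ends of a wall face each other. Any other site is in front of $w\in W$ exactly when it is higher than $w$.

Take two sites of $U\cup W$ that do not form a wall. The lower one is behind the higher one, so they are not facing. A pair $(u,d)\in U\times D$ is facing exactly when $d$ is higher than $u$. This proves (1)–(3).

Finally, perturb the sites as in Section 2.4, moving each line with its site. This removes all collinearities and preserves (1)–(3). ∎

### 5.2 Crossing-Free Matchings in Upward Drawings

Kratochvíl, Lubiw and Nešetřil [KLN91] proved hardness results for crossing-free subgraphs of drawn graphs. We need the upward condition, so we give a direct reduction.

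*Proof of Lemma 4.1.* We reduce from 3-colourability of planar graphs, which is NP-complete [GJS76].

Every planar graph $\Gamma$ has a *visibility representation* on an integer grid of linear size, computable in polynomial time [RT86, TT86]. The vertices $v$ are pairwise disjoint vertical bars $\{x_v\}\times[b_v,b'_v]$. Each edge $e=vw$ is a horizontal segment, at height $y_e$, that joins the bars of $v$ and $w$ and meets no other bar.

Stretch the picture vertically, extend the bars slightly, and shift the edges by distinct smaller amounts. After rescaling, all coordinates are multiples of $100$, and the heights $y_e$ differ from each other and from all $b_v,b'_v$.

*Paths.* For each vertex $v$ and colour $i\in\{1,2,3\}$, draw the path
$$\gamma_{v,i}:\quad(x_v,b_v)\to(x_v+i,\,b_v+1)\to(x_v+i,\,b'_v-1)\to(x_v,b'_v).$$
For each edge $e=vw$ at $v$, insert into its vertical part the detour
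$$(x_v+i,\ y_e+10i-1)\to\left(\tfrac{x_v+3x_w}4,\ y_e+10i\right)\to(x_v+i,\ y_e+10i+1).$$
Each path goes strictly upwards, and no corner of a path lies on another path. For $v\ne w$, the paths $\gamma_{v,i}$ and $\gamma_{w,j}$ cross properly if $vw$ is an edge and $i=j$. Otherwise they are disjoint.

*The drawing.* Let $\omega=(K,1)$, where $K$ is twice the width of the picture. Let $\lambda>0$ be a sufficiently small inverse polynomial.

Put $(x_v,b_v)$ in $U$ and $(x_v,b'_v)$ in $D$. Replace each corner $z$ by the two vertices $z^-=z-\lambda\omega\in U$ and $z^+=z+\lambda\omega\in D$, joined by a *short* edge. Replace each path segment, going up from $z_1$ to $z_2$, by the *long* edge $z_1^-z_2^+$. At the two ends of a path, $z^\pm$ means $z$ itself. Every edge goes up from $U$ to $D$, and $|U|=|D|$.

Each vertex of $\Gamma$ has become three internally disjoint paths with common ends. In each path, long and short edges alternate, beginning and ending with a long edge. A perfect matching must use the long edges of one of the three paths and the short edges of the other two. So perfect matchings correspond to assignments of colours.

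It remains to determine the crossings in a perfect matching. A short edge stays close to its corner, so it meets no other edge of the matching. Non-consecutive long edges of one path are disjoint.

Suppose two consecutive long edges met. Then $2\lambda\omega=z^+-z^-$ would be a nonnegative combination of their upward directions. This is impossible: both directions lie in the convex cone $\{|x|<Ky\}$, and $\omega$ does not.

So a perfect matching has a crossing exactly when two adjacent vertices of $\Gamma$ receive the same colour. Any two of its edges are disjoint or cross properly. We may therefore perturb as in Section 2.4 to obtain an upward drawing with the same property. ∎

## 6 Rapid Mixing with Few Interior Points

Let $X$ now be an arbitrary set with hull points $H$ and $r\ge1$ interior points. We may assume that no two points lie on a vertical line.

We partition $\Omega$ into products of flip graphs of convex polygons, in the manner of the decomposition method [JSTV04]. We then show that a fraction $2^{-O(r)}$ of each part lies close to a copy of $\Omega(H)$.

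### 6.1 Decomposing the State Space

A triangle $pab$ with $p$ interior and $a,b\in H$ is *ordinary* if

1. no interior point lies on the far side of the line $ab$ from $p$, and
2. $a$ and $b$ lie on the same side of the vertical line through $p$.

Every other triangle with an interior vertex is *pinned*. The *skeleton* of a triangulation is its set of pinned triangles. Let $\Omega_\sigma$ be the set of triangulations with skeleton $\sigma$.

The edges of a triangulation $T$ that join two hull points cut the hull into convex *cells*, whose adjacency graph is a tree. Call a cell *marked* if it contains an interior point. The marked cells consist exactly of the triangles that have an interior vertex. The other cells are single triangles.

**Lemma 6.1.** *A skeleton has at most $10r$ triangles.*

*Proof.* At most $3r$ edges join two interior points, so at most $6r$ triangles have two or more interior vertices. A triangle that violates (2) contains the beginning of a vertical ray from $p$, so there are at most $2r$ of these.

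A triangle that violates (1) is determined by a marked cell together with a tree edge at that cell that leads towards another marked cell. Root the tree. At most $r$ of these pairs use the edge to the parent. Charge each remaining pair to a nearest marked cell below its edge. No cell is charged twice, so there are at most $2r$ pairs in all. ∎

**Lemma 6.2.** *A skeleton $\sigma$ divides the rest of the hull into at most $30r$ convex polygons with no point of $X$ inside. Each has at most one interior point of $X$ as a vertex. The set $\Omega_\sigma$ is obtained by triangulating these polygons independently and arbitrarily.*

*Proof.* Take $T\in\Omega_\sigma$, and group its unpinned triangles into edge-connected regions. These regions depend only on $\sigma$.

Consider a maximal run $pa_0a_1,\dots,pa_{t-1}a_t$ of ordinary triangles around an interior point $p$. By (2), its angle at $p$ is less than $180^\circ$. In particular, the run has pinned triangles on both sides. By (1), the parts of the hull cut off by the edges $a_{i-1}a_i$ contain no interior point. So the region containing the run is the intersection of the hull with the cone $a_0pa_t$. This is a convex polygon, and every triangle $pab$ on its vertices is ordinary.

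Every other region is an edge-connected union of triangles with vertices in $H$, and so is convex. In both cases, retriangulating a region creates no pinned triangle. Each region shares an edge with a pinned triangle, so there are at most $30r$ regions. ∎

Call $T$ *lean* if, in every region with an interior vertex, that vertex lies in a single triangle of the region. By the last inequality of (2.1), at least a fraction $4^{-30r}$ of each $\Omega_\sigma$ is lean. The marked cells of a lean triangulation contain at most $10r+30r=40r$ triangles.

### 6.2 Comparison with the Convex Polygon

Call $T$ and $T'$ *close* if they agree outside a family of convex polygons with the following properties. The polygons have vertices in $H$ and disjoint interiors. Each contains an interior point and is bounded by edges common to $T$ and $T'$. Together they contain at most $40r$ triangles.

**Lemma 6.3.** *There is $J=2^{O(r)}$ such that at most $J$ triangulations are close to any given one. Moreover,*
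$$\sum_{(T,T')\text{ close}}(f(T)-f(T'))^2\le J^3\,\Sigma(f).$$

*Proof.* Fix $T$. Choose one interior point for each polygon, in at most $2^r$ ways. Choose the numbers $s_i$ of triangles in the polygons, in at most $2^{40r}$ ways.

The $i$-th polygon is a connected set in the dual graph of $T$, which has maximum degree $3$. It contains every triangle at its chosen point. A depth-first traversal from a fixed such triangle specifies it in at most $9^{s_i}$ ways. It contains at most $3s_i$ points, so it has at most $30^{3s_i}$ triangulations. This proves the first claim.

By Lawson's theorem, applied inside each polygon, a close pair is joined by a simple flip path all of whose states are close to both ends. Such a path has length at most $J$, and each flip lies on at most $J^2$ of these paths. The Cauchy–Schwarz inequality gives the second claim. ∎

For each triangle with vertices in $H$, fix a triangulation of the points of $X$ that it contains. This extends each $S\in\Omega(H)$ injectively to some $\widehat S\in\Omega$. The extension has two properties.

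- **(E1)** If $S$ and $S'$ differ by a flip, then $\widehat S$ and $\widehat S'$ differ by a flip or are close. Indeed, the flipped quadrilateral contains at most $2r+2$ triangles of $\widehat S$.
- **(E2)** Every lean $T$ is close to some $\widehat S$. Indeed, one may take any $S$ that contains all edges of $T$ between hull points.

*Proof of Theorem 1.3.* The case $r=0$ is Theorem 2.3, so let $r\ge1$. Given $f$, let $\bar f$ be the average of $f(\widehat S)$ over $S\in\Omega(H)$. The Poincaré inequality on $\Omega(H)$, together with (E1) and Lemma 6.3, gives
$$\sum_S(f(\widehat S)-\bar f)^2\le\kappa_n(1+J^3)\,\Sigma(f).$$
Each $\widehat S$ is used at most $J$ times in (E2). Hence
$$\sum_{T\text{ lean}}(f(T)-\bar f)^2\le2J^3\Sigma(f)+2J\sum_S(f(\widehat S)-\bar f)^2\le6J^4\kappa_n\Sigma(f).\tag{6.1}$$

Let $F(\sigma)$ be the average of $f$ on $\Omega_\sigma$. By Lemma 6.2 and Fact 2.2(2),
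$$\sum_\sigma\sum_{T\in\Omega_\sigma}(f(T)-F(\sigma))^2\le\kappa_n\Sigma(f).\tag{6.2}$$
For every $T$ we have $(F(\sigma)-\bar f)^2\le2(f(T)-F(\sigma))^2+2(f(T)-\bar f)^2$. Average this over the lean $T\in\Omega_\sigma$ and use (6.1) and (6.2). This gives
$$\sum_\sigma|\Omega_\sigma|(F(\sigma)-\bar f)^2\le2\cdot4^{30r}(1+6J^4)\kappa_n\Sigma(f).\tag{6.3}$$
The left sides of (6.2) and (6.3) add up to $\sum_T(f(T)-\bar f)^2$. Therefore
$$\operatorname{Var}_\pi f\le2^{O(r)}\kappa_n\mathcal D(f).\tag{6.4}$$

To pass to entropy, we follow [AFST26] and compare entropy with variance only on the projected measure $\bar\pi(\sigma)=\pi(\Omega_\sigma)$. Let $t$ be the number of triangles in a triangulation of $X$. By Lemmas 6.1 and 6.2 and by (2.1),
$$4^{t-10r}(2n^2)^{-30r}\le|\Omega_\sigma|\le4^t.$$
There are at most $n^{30r}$ skeletons, so $\bar\pi(\sigma)\ge n^{-O(r)}$.

Let $g(\sigma)^2$ be the average of $f^2$ on $\Omega_\sigma$, with $g\ge0$. Then $g\ge|F|$ and $\mathbb E_{\bar\pi}g^2=\mathbb E_\pi f^2$, so $\operatorname{Var}_{\bar\pi}g\le\operatorname{Var}_\pi f$. The law of total entropy, Fact 2.2 and (6.4) now give
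$$\operatorname{Ent}_\pi f^2\le\operatorname{Ent}_{\bar\pi}g^2+\kappa_n\mathcal D(f)\le O(r\log n)\operatorname{Var}_\pi f+\kappa_n\mathcal D(f)\le2^{O(r)}\kappa_n\log n\cdot\mathcal D(f).$$
The theorem follows from Fact 2.2(1) and Theorem 2.3. ∎

Corollary 1.4 is immediate from Theorems 1.2 and 1.3.

## A Crossing-Free Perfect Matchings and Plane Graphs

A *plane graph* on $X$ is any crossing-free set of segments with endpoints in $X$.

**Theorem A.1.** *Theorem 1.1 also holds for crossing-free perfect matchings of $X$ and for plane graphs on $X$.*

In each case we attach to every structure a weighting that is computable in polynomial time. Call the structure *bad* if the defect of this weighting is at least its level. We find a number $Z$ with two properties.

- At most $Zn^{O(m^2)}e^{-\Omega(k/m)}$ structures are bad.
- There are at least $Zn^{-O(m)}$ structures if $G$ has a crossing-free perfect matching.

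By Lemma 4.3, the proof of Theorem 1.1 then applies with $k=\Theta(m^a)$. In both cases, $Z$ has the growth rate of the double chain found in [GNT00].

*Proof for perfect matchings.* Use only the inner sites, with $3s$ points in each chain, so that $k=3s-1$. Put $Z=3^n$. For a facing pair, let $\beta_{uv}$ be the number of matching edges between $Q_u$ and $Q_v$. Take the defect at level $s$.

Label a point F if its partner is in a chain in front. Label it ")" if its partner is an earlier point of its own chain. Label it "(" otherwise.

By Lemma 3.1(2), bracket matching recovers the edges inside each chain, and the unmatched brackets are the edges to chains behind. By (P1) and (P2), non-crossing edges that leave one side of $Q_v$ appear along the chain in the angular order of their target sites. So, by Lemma 3.1(3), the labels and the numbers of edges between each two chains determine the matching.

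Let $f_v$ be the number of labels F in $Q_v$. Let $g_v$ be the number of labels "(" minus the number of labels ")". An edge counted in $f_v-\beta(v)$ is counted in $g_w$ at its other end. So the defect is at most $\sum_v(|f_v-s|+g_v)$.

Now label all points uniformly at random. For fixed signs $\xi_v$, the quantity $\sum_v(\xi_v(f_v-s)+g_v)$ is a centred sum of $n$ independent variables, each with range of length $2$. By Hoeffding's inequality, it is at least $s$ with probability at most $e^{-s^2/(2n)}\le e^{-s/(6m)}$. Summing over signs and edge counts, at most $3^n2^mn^{m^2}e^{-s/(6m)}$ matchings are bad.

For the lower bound, pair the inner sites as in Lemma 4.5. In each chain, choose $s$ points to be joined to the partner chain, and match the other $2s$ points among themselves without crossings. This gives $\binom{3s}s\mathrm{Cat}_s\ge3^{3s}/n^3$ choices per chain. ∎

*Proof for plane graphs.* Take $X=X(G,k,0)$ and $N=(m-3)k$. Extend each plane graph to a triangulation by a fixed greedy rule. Use the profile and the weighting of that triangulation, at level $k$.

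Add to the graph all chain edges and all edges of the profile. For a given profile, this operation is at most $2^{N+m^2}$-to-one. The result is determined by its edges in the channels.

Within a channel, the edges between the two chains cut out $t<n$ pieces. Each piece has a stretch of chain on either side, and the two stretches are not both empty. A stretch seen from behind also carries a crossing-free set of chords. Counted by chain edges, stretches seen from the front and from behind have the generating functions
$$A_F(z)=\frac1{1-z},\qquad A_B(z)=\frac1{1-S(z)},\qquad\text{where }S=z+\frac{S^2}{1-S}$$
counts dissections of a pocket. Equivalently, $A_B$ is the smaller root of $A_B+2/A_B=3-z$.

For $|\theta|\le1/10$ put
$$z_F(\theta)=1-e^{-\theta}/\sqrt2,\qquad z_B(\theta)=3-2\sqrt2\cosh\theta.$$
Then $A_F(z_F(\theta))$ and $A_B(z_B(\theta))$ are both at most $\sqrt2e^\theta$.

Let $i,j\in\{F,B\}$ be the types of the two sides of the channel $\{u,v\}$. Fillings with $t$ pieces have the generating function $(A_i(z)A_j(z')-1)^t$, which is at most $1$ at $z=z_i(\theta)$ and $z'=z_j(-\theta)$. So the channel has at most
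$$n\,z_i(\theta)^{-a_{uv}}z_j(-\theta)^{-a_{vu}}$$
fillings. Moreover,
$$\log\frac{z_F(\theta)}{z_F(0)}=(1+\sqrt2)\theta+O(\theta^2),\qquad\log\frac{z_B(\theta)}{z_B(0)}=O(\theta^2).$$

In each channel take $\theta=\pm c/m$, with the sign of $\alpha_{uv}-\alpha_{vu}$ and a small absolute constant $c$. Put $Z=\bigl(2/(z_F(0)z_B(0))\bigr)^N$. By Lemma 3.2 and (4.1), the number of bad graphs is at most
$$Zn^{O(m^2)}\exp\bigl(-(1+\sqrt2)ck/m+O(c^2k/m)\bigr)=Zn^{O(m^2)}e^{-\Omega(k/m)}.$$

For the lower bound, pair the inner sites as in Lemma 4.5. The weights $z_F(0)^{a+b}$, over nonnegative integer pairs $(a,b)\ne(0,0)$, sum to $1$. So the number of fillings between two paired chains is $z_F(0)^{-2k}$ times the probability that the random walk with these steps visits $(k,k)$. The step law is aperiodic, is symmetric in the two coordinates and has exponential tails. By the local limit theorem, this probability is $\Omega(1/k)$.

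The hull of each inner chain has $[z^k]S=\Theta(k^{-3/2}z_B(0)^{-k})$ dissections, a little Schröder number. The $N$ chain edges may be present or absent independently. Together these choices give at least $Zn^{-O(m)}$ plane graphs. ∎
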